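# The $L^p$ Poincaré inequality for differential forms on semialgebraic sets, for every $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $L^p$ cohomology of a bounded semialgebraic or subanalytic manifold is finite dimensional, and that the Poincaré inequality for forms holds, for every $p\in[1,\infty]$. For arbitrary singularities this was known for $p$ large or close to $1$. Our main estimate is uniform in $p$ and in definable families. For $p=2$ it gives discrete spectrum and Weyl's law for the Hodge Laplacian in every degree, in particular on the regular part of any projective variety.

## 1. Results

Fix a polynomially bounded o-minimal structure on the real field, such as the semialgebraic or the globally subanalytic sets. "Definable" refers to this structure.

Let $M\subset\mathbb R^n$ be a bounded definable smooth submanifold with the induced metric. Its closure may have arbitrary singularities. Let $Z^k_p(M)$ be the space of $L^p$ $k$-forms that are closed in the sense of distributions. A form in $Z_p^k(M)$ is *exact* if it equals $d\xi$ with $\xi\in L^p$. The quotient by the exact forms is $H^k_p(M)$.

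### Previous results

Shartser [Sh] proved the inequality $\|\xi\|_p\le C\|\omega\|_p$, for a suitable primitive $\xi$ of $\omega$, on compact semialgebraic sets when $p\gg1$. Valette computed $H^k_p$ in the subanalytic setting for $p=\infty$ [V1], and for $p$ large or close to $1$ [V2]. The strongest general results I know are in [V3]: finite dimensionality, the Poincaré inequality, duality and Hodge decomposition. They too require $p$ large or close to $1$, with thresholds depending on $M$.

For intermediate $p$, the results known to me restrict either the degree or the singularities:

- functions [VV, LT];
- cones and horns [Ch, Yo];
- complex varieties with isolated singularities, for $p=2$ [HP, Oh].

For projective varieties of complex dimension $d$ with isolated singularities, Grieser and Lesch [GL] proved that the Hodge Laplacian has discrete spectrum in degrees other than $d$ and $d\pm1$.

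### New results

**Theorem 1.** Let $(M_\tau)$ be a uniformly bounded definable family of smooth $m$-dimensional submanifolds of $\mathbb R^n$, $m\ge1$. There is a constant $C$ with the following property. For all $\tau$, all $k$, all $p\in[1,\infty]$ and all $r\in(0,1]$, there are a closed subspace $Z_r\subset Z^k_p(M_\tau)$ with
$$\operatorname{codim}Z_r\le C\big(\operatorname{vol}(M_\tau)\,r^{-m}+r^{1-m}\big)$$
and a linear operator $K_r$ on $Z_r$ such that
$$dK_r\omega=\omega,\qquad \|K_r\omega\|_p\le r\|\omega\|_p .$$

**Corollary 2.** For every $k$ and every $p\in[1,\infty]$:

1. $\dim H^k_p(M_\tau)$ is finite, and bounded independently of $p$ and $\tau$.
2. The exact forms on $M$ form a closed subspace. Each exact $\omega$ has a primitive $\xi$ with $\|\xi\|_p\le C(M,p)\|\omega\|_p$.
3. Every bounded sequence of exact forms has a subsequence with primitives converging in $L^p$.

For $p=2$, let $d$ have its maximal domain and let $d^*$ be its Hilbert space adjoint. Let $\mathcal N_M(\lambda)$ be the rank of the spectral projection on $[0,\lambda]$ of $\Delta=dd^*+d^*d$ acting on $k$-forms.

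**Theorem 3.** In every degree, $\Delta$ has compact resolvent. In a family as in Theorem 1,
$$\mathcal N_{M_\tau}(\lambda)\le C\big(\operatorname{vol}(M_\tau)\lambda^{m/2}+\lambda^{(m-1)/2}\big)\qquad(\lambda\ge1).\tag{1}$$
For each $M$, with $v_m$ the volume of the unit ball of $\mathbb R^m$,
$$\lim_{\lambda\to\infty}\lambda^{-m/2}\mathcal N_M(\lambda)=\binom mk\frac{v_m\operatorname{vol}(M)}{(2\pi)^m}.$$

Real and complex projective spaces have isometric semialgebraic embeddings in Euclidean space. So these results apply to the regular part of every pure-dimensional projective variety with the Fubini–Study metric. We do not identify the groups $H^k_p$ topologically.

The proof transfers the problem to a weighted complex on an orthant, in which the coordinate directions are ordered by length. There we integrate out one variable at a time, shortest direction first. This creates logarithmic weights, which we control in the real exponential field.

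## 2. Conventions and quoted results

The constants in $\lesssim$ and $\sim$ never depend on the parameters of a family, on the point, or on $p$. "Exp-definable" means definable in $(\mathbb R,+,\cdot,\exp)$, which is o-minimal [Wi]. We treat $p$ as a parameter through $1/p\in[0,1]$.

We use cell decomposition and uniform finiteness [D] freely, as well as McShane's definable formula for extending Lipschitz functions. Stokes' formula and the identity $d\Phi^*=\Phi^*d$ hold for pull-backs of smooth forms by locally Lipschitz maps, by mollification. We also use five published results.

**(P)** [DS] For a definable $f(x,y)\ge0$, $y\in\mathbb R$, there is a finite definable partition on each piece of which $f=0$ or $f\sim c(x)|y-\theta(x)|^\alpha$. Here $c,\theta$ are definable and $\alpha\in\mathbb R$.

**(V)** [V4, Theorem 2.2] For a definable family of subsets of $\mathbb R^n$ with empty interior, there is a uniformly bi-Lipschitz definable family of homeomorphisms of $\mathbb R^n$ that makes $e_n$ a regular vector. The images then lie in finitely many graphs of uniformly Lipschitz definable families of functions on $\mathbb R^{n-1}$.

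**(Q)** [KP] In any o-minimal structure, a definable family of sets splits into finitely many definable families whose members have inner and Euclidean distances uniformly comparable.

**(W)** [Wi, JW] An exp-definable function of $x$ is, piecewise, a coordinate of an exp-definable solution $z(x)$ of a square polynomial system in $x,z,e^x,e^z$ with nonzero Jacobian in $z$.

**(E)** In Theorem 1, $\operatorname{vol}(M_\tau)\lesssim1$, and $M_\tau$ is covered by $\lesssim\operatorname{vol}(M_\tau)r^{-m}+r^{1-m}$ balls of radius $r\le1$. This is the bound on entropy by Vitushkin variations [YC, Chapter 3], combined with uniform finiteness.

Call a family of spaces of closed $L^p$ forms **uniformly solvable** if each has a linear operator $K$ into $L^p$ such that $\|K\|\lesssim1$ and $I-dK$ has rank $\lesssim1$.

Equivalently, $d$ has a linear right inverse of norm $\lesssim1$ on a subspace of codimension $\lesssim1$. Indeed, such an inverse extends to the closure of the subspace, and a closed subspace of codimension $N$ is the range of a projection of norm at most $N+2$. We need not track degrees, since we can take homogeneous parts.

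## 3. Three lemmas in the exponential field

Throughout, $\pi$ is a parameter ranging over an exp-definable set. The first proof adapts Rosenlicht's asymptotic integration [R] to families.

**Lemma 4.** Let $f(\pi,y)\ge0$ be exp-definable on a family of bounded intervals $I_\pi$, and bounded for each $\pi$. Then $\|f(\pi,\cdot)\|_{L^p(I_\pi)}$ is equivalent to an exp-definable function of $(\pi,p)$.

*Proof.* The case $p=\infty$ is clear. Otherwise, replacing $f$ by $f^p$ and adjoining $p$ to $\pi$, we may assume $p=1$.

Call an exp-definable subset of $\{f>0\}$ *good* if its fibres over $\pi$ are finite, or if they are open and the set carries an exp-definable $G$, $C^1$ in $y$, with $|\partial_yG|\sim f$. The variation of $G$ on the fibres of an exp-definable set is exp-definable. So it suffices to cover $\{f>0\}$ by finitely many good sets.

If this is impossible, some ultrafilter $\mathcal U$ of exp-definable subsets of $\{f>0\}$ contains no good set. Germs along $\mathcal U$ of exp-definable functions form a field with derivation $'=\partial_y$. Let $\mathcal C$ be the subfield of germs of functions of $\pi$.

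Write $a\preceq b$ if $|a|\lesssim|b|$ on some member of $\mathcal U$. This is a total preorder, with associated relations $\asymp$ and $\prec$. Put $a^\dagger=a'/a$. Call $a\ne0$ *wide* if $a\not\asymp c$ for all $c\in\mathcal C$. Then
$$a\text{ wide and }h\preceq1\quad\Longrightarrow\quad h'\prec a^\dagger.\tag{2}$$
Otherwise $|a^\dagger|\lesssim|h'|$ on a cell in $\mathcal U$ on whose fibres $h$ is monotone and uniformly bounded. Then $\log|a|$ has uniformly bounded oscillation on these fibres, so $a$ is not wide.

By (W) and implicit differentiation, $f$ lies in a differential field $\mathcal E\supset\mathcal C$ of finite transcendence degree over $\mathcal C$. Suppose $a_1,\dots,a_l\in\mathcal E$ are wide and $a_1^\dagger\prec\dots\prec a_l^\dagger$. A nontrivial Laurent monomial in the $a_i$ has logarithmic derivative $\asymp a_j^\dagger$ for some $j$, so it is wide by (2). Hence every nonzero polynomial in the $a_i$ over $\mathcal C$ has a strictly dominant term, and the $a_i$ are algebraically independent. So $l$ is bounded.

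If $f\asymp c\in\mathcal C$, take $G=cy$. Otherwise, by the bound just proved, there is a wide $a\in\mathcal E$ with $a^\dagger$ minimal. Put $F=f/a^\dagger$.

- If $F\asymp c\in\mathcal C$, take $G=c\log|a|$.
- If $F$ is wide, then $h=a^\dagger/F^\dagger\preceq1$. Take $G=hF$. By (2), $G'=F(h'+a^\dagger)\asymp f$.

In every case $\mathcal U$ contains a good set, a contradiction. ∎

Call a family of seminorms on a finite-dimensional space $V$ **tame** if
$$|v|_\pi\sim\max_\alpha w_\alpha(\pi)|l_\alpha(v)|,$$
with finitely many fixed linear forms $l_\alpha$ and exp-definable weights $w_\alpha\ge0$. Tameness can be checked on the pieces of a finite exp-definable partition.

On a piece where $w_1\ge w_2\ge\cdots$, consider the flag $V_j=\bigcap_{\alpha\le j}\ker l_\alpha$. In any basis compatible with it,
$$\Big|\sum x_ee\Big|_\pi\sim\max_e|x_e|\,|e|_\pi.$$
Indeed, if $e\in V_{j-1}\setminus V_j$, then $|e|_\pi\sim w_j$ and $x_e$ is a combination of $l_1,\dots,l_j$. Any two flags have a common compatible basis. Therefore:

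- two tame families are, piecewise, diagonal up to equivalence in a common fixed basis;
- the quotient of a tame family under a fixed linear surjection is tame.

**Lemma 5.** Let $b_0(\pi)<\dots<b_N(\pi)$ be exp-definable. Let $|\cdot|_0$ and $|\cdot|_1$ be tame families on $V$ indexed by $(\pi,y)$, $y\in[b_0,b_N]$. Assume that for each $\pi$ both are bounded above, and $|\cdot|_1$ is bounded below, by positive multiples of a fixed norm. Then the seminorm
$$(x_0,\dots,x_N)\mapsto\inf\Big\{\big\||X|_0\big\|_p+\big\||X'|_1\big\|_p:\ X\in W^{1,p}([b_0,b_N];V),\ X(b_i)=x_i\Big\}$$
is tame in $(\pi,p)$.

*Proof.* Partition the parameter set and insert further exp-definable points $b_i$, so that both families are diagonal in a fixed basis on each subinterval. Forgetting the extra values is a quotient. So it suffices to treat
$$Q(x_0,x_1)=\inf\{\|vX\|_p+\|uX'\|_p:\ X(a)=x_0,\ X(b)=x_1\}$$
for scalar $X$ on $[a,b]$, with exp-definable weights $v\ge0$ and $u>0$.

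By Hölder's inequality, the infimum of $\|uX'\|_p$ for a change of $X$ by $1$ on $[a,y]$ is $\operatorname{cap}(a,y)=\|1/u\|_{L^{p'}(a,y)}^{-1}$. It is approached by monotone functions. Put $A_0=\inf_xQ(1,x)$ and $A_1=\inf_xQ(x,1)$. Then
$$A_0\sim\min\Big(\|v\|_{L^p(a,b)},\ \inf_{a<y\le b}\big(\|v\|_{L^p(a,y)}+\operatorname{cap}(a,y)\big)\Big).$$
For the upper bound, use $X=1$ or let $X$ decrease to $0$ on $[a,y]$. For the lower bound, consider the first point, if any, where $X=1/2$. The formula for $A_1$ is symmetric. By Lemma 4, the numbers $A_0$, $A_1$ and $c=\operatorname{cap}(a,b)$ are equivalent to exp-definable functions.

Take near-minimizers for these three quantities with values in $[0,1]$. Their pointwise minima and maxima show that
$$Q(1,0)\lesssim A_0+c,\qquad Q(0,1)\lesssim A_1+c,\qquad Q(1,1)\lesssim A_0+A_1.$$
If $|x_0|\ge|x_1|$, write $(x_0,x_1)=x_1(1,1)+(x_0-x_1)(1,0)$, and argue symmetrically otherwise. This gives
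$$Q(x_0,x_1)\lesssim A_0|x_0|+A_1|x_1|+c|x_0-x_1|.$$
The reverse inequality follows from the definitions. ∎

**Lemma 6.** Let finitely many exp-definable families $\lambda_\pi(t,y)$ be uniformly Lipschitz on $[0,\infty)^d\times[0,\infty)$, and let $R\ge1$ be a further parameter. There are exp-definable families of uniformly Lipschitz functions $0=b_0(t)<\dots<b_N(t)$, with $b_{i+1}-b_i\ge1$ and $b_N\ge R$, with the following property. For each given $\lambda$, each $t$ and each interval $[b_i(t),b_{i+1}(t)]$, up to a uniformly bounded additive error, either $\lambda+y/4$ is nonincreasing or $\lambda+3y/4$ is nondecreasing.

*Proof.* Fix one $\lambda$ and let $c\in(1/4,3/4)$. For given $(\pi,t)$ and all but finitely many $c$, the function $y\mapsto\lambda+cy$ is constant on no interval. It is then monotone between its consecutive strict local extrema $y_1<\dots<y_l$ in $(0,R)$, and on the two end intervals.

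Take a cell decomposition in $(\pi,R,t,c)$, compatible with the exceptional set. Choose it so that on each nonexceptional cell the $y_j$ have fixed number and type, and $y_j$ and $\mu_j=\lambda(t,y_j)+cy_j$ are $C^2$. Call a cell *open* if its fibres in $(t,c)$ are open. Open cells are nonexceptional.

On an open cell, a minimum point $y_j$ minimizes between the adjacent extrema or endpoints. So for $(\tilde t,\tilde c)$ near $(t,c)$,
$$\mu_j(\tilde t,\tilde c)\le\mu_j(t,c)+L|\tilde t-t|+(\tilde c-c)\,y_j(t,c),$$
where $L$ is the Lipschitz constant. Thus $|\nabla_t\mu_j|\le L$ and $\partial_c\mu_j=y_j$. The same holds for maxima.

Hence $\nabla_ty_j=\partial_c\nabla_t\mu_j$. Each component of $\nabla_t\mu_j$ is bounded and has boundedly many intervals of monotonicity in $c$. Therefore $\int|\nabla_ty_j|\,dc\lesssim1$.

Choose $C$ large. For a dense set of $t$, consider those $c$ for which $(t,c)$ is in an open cell and all $|\nabla_ty_j|<C$. They form a set of measure at least $1/4$ with boundedly many components. This set therefore meets a fixed finite grid $\Gamma\subset(1/4,3/4)$.

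For each $c\in\Gamma$, each open cell and each $j$, apply (Q) to the set where $|\nabla_ty_j(\cdot,c)|<C$. On each piece $y_j(\cdot,c)$ is uniformly Lipschitz. Extend it by McShane's formula and truncate to $[0,R]$.

Collect these functions for all $\lambda$, add $0$ and $R$, and sort them pointwise. The monotonicity alternative holds between consecutive functions for a dense set of $t$, hence for all $t$ by continuity. Finally add $i$ to the $i$-th function. This introduces only a bounded error, since $\lambda$ is Lipschitz. ∎

## 4. The model problem

Let $O_n=[0,\infty)^n$ and $T_i=t_1+\dots+t_i$. Let $V$ be a finite-dimensional space with an operator $\partial$ such that $\partial^2=0$.

A family of norms $|\cdot|_{\pi,t}$ on $V$, $t\in O_n$, is **admissible** if it is tame in $(\pi,t)$ and $|v|_{\pi,t}\lesssim|v|_{\pi,\tilde t}$ whenever $|t-\tilde t|\le1$. No bound on $\partial$ is assumed. For $V$-valued forms on $O_n$ put
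$$D(a\otimes v)=da\otimes v+(-1)^{\deg a}a\otimes\partial v,\qquad\Big|\sum_Idt_I\otimes v_I\Big|_t=\sum_I\Big(\prod_{i\in I}e^{T_i}\Big)|v_I|_{\pi,t}.$$
The $L^p$ norms are taken with respect to Lebesgue measure.

Fix $\chi\in C_c^\infty((0,1)^n)$ with $\chi\ge0$ and $\int\chi=1$, and set $J\alpha(t)=\int\alpha(t+b)\chi(b)\,db$. The operator $J$ commutes with $D$. Every partial derivative of $J\alpha$ has $L^p$ norm $\lesssim\|\alpha\|_p$, with a constant depending on its order. Translations by $b\in[0,1]^n$ and contractions with $\partial/\partial t_i$ are bounded. So Cartan's formula gives, for closed $\alpha$,
$$\alpha-J\alpha=DK_0\alpha,\qquad\|K_0\|\lesssim1.\tag{3}$$

**Proposition 7.** For an admissible family, the $D$-closed $L^p$ forms on $O_n$ are uniformly solvable.

*Proof.* We use induction on $n$. For $n=0$ take $K=0$.

Let $n\ge1$. Write $t=(t',y)$ and $\mu=e^{T_{n-1}}$, with $T_0=0$. Thus $|dy|=\mu e^y$, and $|dt_i|\le\mu$ for $i<n$.

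Replace each weight $w_\alpha(t)$ by $\sup_{\tilde t}w_\alpha(\tilde t)e^{-L|t-\tilde t|}$ with $L$ large. By admissibility this gives an equivalent norm. After partitioning the parameters and discarding zero weights, we may assume that $|v|_t=\max w_\alpha(t)|l_\alpha(v)|$ with all $\log w_\alpha$ uniformly Lipschitz.

*Step 1: straightening.* Fix $R\ge1$ and apply Lemma 6 to the $\log w_\alpha$. Smooth the $b_i$ by a one-sided convolution at unit scale. This changes them by $O(1)$, changes their gaps by bounded factors, and makes their first and second derivatives bounded.

Let $Y(t',u)$, $u\in[0,N]$, be the piecewise affine function of $u$ with $Y(t',i)=b_i(t')$, and put $\ell=\partial_uY\ge1$. We use the coordinates $(t',u)$. In the formula
$$dy=\ell\,du+\sum_{i<n}\partial_iY\,dt_i,$$
the coefficients $\partial_iY$ are bounded and $|dt_i|\le|dy|$. So the norm on forms is equivalent to the diagonal one with $|du|=\mu e^Y/\ell$.

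*Step 2: the fibre complex.* Let $F$ be the space of $\varphi=f+du\,g$ with $f\in W^{1,p}([0,N];V)$ and $g\in L^p([0,N];V)$. Define
$$D_F\varphi=\partial f+du\,(f'-\partial g),$$
$$\|\varphi\|_{t'}=\Big\|\,|f|_{(t',Y)}+\mu e^Y\ell^{-1}|g|_{(t',Y)}\Big\|_{L^p(\ell\,du)},\qquad[\varphi]_{t'}=\|\varphi\|_{t'}+\mu^{-1}\|D_F\varphi\|_{t'}.$$
Both norms change by bounded factors when $t'$ moves by at most $1$.

Define the surjection
$$S:F\to V'=V^{N+1}\oplus V^N,\qquad S\varphi=\Big((f(i))_i,\ \big(\textstyle\int_i^{i+1}g\big)_i\Big).$$
It intertwines $D_F$ with $\partial'(x_i,z_i)=(\partial x_i,\ x_{i+1}-x_i-\partial z_i)$. Give $V'$ the quotient norm $|\cdot|'_{t'}$ of $[\cdot]_{t'}$. Then $|\partial'v|'\le\mu|v|'$.

This family, with parameters $(\pi,p,R)$, is admissible. Only tameness needs proof, and for this we may use the unsmoothed $b_i$. Let $G$ be any primitive of $g$, and regard $X=(f,G)$ as a function of $y$. Then $[\varphi]\sim\||X|_0\|_p+\||\partial_yX|_1\|_p$, where
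$$|(v,\bar v)|_0=|v|+\mu^{-1}|\partial v|,\qquad|(v,\bar v)|_1=\mu e^y|\bar v|+e^y|v-\partial\bar v|.$$
These families are tame, and $S\varphi$ is a fixed linear function of the values $X(b_i)$. So Lemma 5 applies.

At each integer point $t'$, lift an Auerbach basis of $V'$ to get a right inverse of $S$ of norm $\lesssim1$. Glue these with a partition of unity at unit scale. We obtain right inverses $E_{t'}$ of $S$, smooth in $t'$, with
$$[E_{t'}v]_{t'}+\sum_i[\partial_iE_{t'}v]_{t'}\lesssim|v|'_{t'}.\tag{4}$$

Put $H\varphi(u)=\int_0^ug$. We claim that on $\ker S$,
$$D_FH+HD_F=I,\qquad\|H\varphi\|_{t'}\lesssim\mu^{-1}\|\varphi\|_{t'}.\tag{5}$$
The identity follows from $f(0)=0$. For the estimate, the function $G_\alpha=l_\alpha(H\varphi)$ of $y$ vanishes at every $b_i$. On $[b_i,b_{i+1}]$, integrate from the left in the first case of Lemma 6 and from the right in the second. In both cases
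$$w_\alpha(y)|G_\alpha(y)|\lesssim\int_{b_i}^{b_{i+1}}e^{-|y-z|/4}\,e^zw_\alpha(z)|G_\alpha'(z)|\,dz.$$
Young's inequality gives (5).

*Step 3: solving for $y\le R$.* Let $\alpha$ be closed. Let $\beta$ be $J\alpha$ in the coordinates $(t',u)$, viewed as an $F$-valued form on $O_{n-1}$. Its $f$-components are continuous in $u$, because the $\partial_iY$ are.

Write $D=d'\pm D_F$, where $d'$ differentiates in $t'$. The bounds on the derivatives of $J\alpha$ and $b_i$ show that $\|\beta\|_{t'}+\mu^{-1}\|d'\beta\|_{t'}$ has $L^p$ norm $\lesssim\|\alpha\|_p$. Since $D\beta=0$, the same is true of $[\beta]_{t'}$.

So $S\beta$ is a closed $V'$-valued form of norm $\lesssim\|\alpha\|_p$. By induction, for $\alpha$ in a subspace of bounded codimension, $S\beta=D\eta$, with $\eta$ linear in $\alpha$ and $\|\eta\|_p\lesssim\|\alpha\|_p$.

The form $\gamma=\beta-D(E\eta)$ is closed and $S\gamma=0$. By the Leibniz rule,
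$$D(E\eta)=ES\beta+d'E\wedge\eta\pm(D_FE-E\partial')\eta.$$
Hence (4) gives $\|\gamma\|_{t'}\lesssim[\beta]_{t'}+\mu|\eta|'_{t'}$.

Extend $H$ to $F$-valued forms with the sign $(-1)^{\deg}$. By (5), $\gamma=DH\gamma$ and
$$\|H\gamma\|_{t'}\lesssim[\beta]_{t'}+|\eta|'_{t'}.$$
Thus $E\eta+H\gamma$ is a primitive of $\beta$ of norm $\lesssim\|\alpha\|_p$. With (3), we obtain operators $K_R$ into $L^p(O_{n-1}\times[0,R])$ such that $\|K_R\|$ and the rank of $I-DK_R$ are bounded independently of $R$.

*Step 4: the limit.* For each $\alpha$, the forms $JK_R\alpha$ are bounded in $C^\infty$ on compact sets as $R\to\infty$. Let $K\alpha$ be their limit along a fixed ultrafilter. Then $K$ is linear, and $\|K\|\lesssim1$ by Fatou's lemma. A rank bound survives pointwise limits, since linear independence is detected by finitely many test forms. So $J-DK$ has bounded rank, and (3) completes the proof. ∎

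## 5. Coordinates on a definable open set

This section and the next prove the following.

**Proposition 8.** Let $(U_\tau)$ be a uniformly bounded definable family of open subsets of $\mathbb R^n$, and let $w_\tau:U_\tau\to(0,\infty)$ be a definable family of continuous functions. Then the closed forms in $L^p(U_\tau,w_\tau\,dx)$ are uniformly solvable.

We omit $\tau$ from the notation, and partition the parameter set into finitely many pieces when needed.

### 5.1. Towers

A *tower* consists of uniformly Lipschitz definable families of functions
$$-A_j=\theta_{j,0}\le\dots\le\theta_{j,q}=A_j\quad\text{of }x_{<j}=(x_1,\dots,x_{j-1}),\qquad1\le j\le n,$$
where the $A_j$ are constants. Its *gaps* are $\phi_{j,i}=\theta_{j,i+1}-\theta_{j,i}$. Its *cells* are the subsets of the box $\prod[-A_j,A_j]$ defined by fixing all the signs of $x_j-\theta_{j,i}(x_{<j})$.

If $\theta_{j,i}<x_j<\theta_{j,i+1}$, put $a_j^-=x_j-\theta_{j,i}$ and $a_j^+=\theta_{j,i+1}-x_j$. If $x_j$ equals some $\theta_{j,i}$, put $a_j^\pm=0$. Let $\ell_j=\min(a_j^-,a_j^+)$, a Lipschitz function.

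A *positive expression* is built from positive variables by sums, products and real powers. Its logarithm is an exp-definable Lipschitz function of the logarithms of the variables.

The next lemma follows the method of Valette's Lipschitz triangulations [V5].

**Lemma 9.** Suppose given a ball and finitely many definable families of functions $f\ge0$ on $\mathbb R^n$. After a uniformly bi-Lipschitz definable change of coordinates, there is a tower whose box contains the image of the ball and which has the following property. On each cell, each $f$ and each gap is either identically zero or equivalent to a positive expression in the nonzero $a_l^\pm$ and finitely many positive functions $c(\tau)$. For $\phi_{j,i}$, only $l<j$ occur.

*Proof.* For $n=0$, partition the parameters.

For $n\ge1$, apply (P) in each coordinate direction. Let $Z$ be the union of the boundaries of all pieces and the closures of the graphs of all centres $\theta$. Moving parallel to one axis at a time, we get, for a fixed $c>0$,
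$$f(y)\sim f(x)\quad\text{if }|y-x|\le c\operatorname{dist}(x,Z).\tag{6}$$
This property is invariant under bi-Lipschitz maps. By (V), normalized to fix the origin, we may assume that $Z$ lies in finitely many Lipschitz graphs. Sort these, truncate them at a large height $\pm A_n$, and add the constants $\pm A_n$. This gives the $\theta_{n,i}$.

Between consecutive graphs, $\operatorname{dist}(x,Z)\gtrsim\ell_n$. Fix a vertical interval between two such graphs. By (6), $f$ vanishes either everywhere or nowhere on it. On its lower half, $f$ changes by a bounded factor when $a=a_n^-$ does.

Apply (P) again. Piecewise, $f\sim c|a-\vartheta|^\alpha$, with $c,\vartheta$ functions of $(\tau,x_{<n})$. Cut further at $a=|\vartheta|/2$ and $a=2|\vartheta|$. Between these two points $f$ is equivalent to a constant, by (6). So on each of boundedly many subintervals of the lower half, $f$ is equivalent to a monomial in $a$. The exponents lie in a fixed finite set, and the jumps between subintervals are by bounded factors.

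The upper half is symmetric. Hence, over each piece of a finite definable partition of the $(\tau,x_{<n})$-space, either $f=0$ or
$$f\sim c\prod_l(a_n^-+c_l)^{\alpha_l}\prod_l(a_n^++c_l')^{\alpha_l'}.$$
Here $c>0$ and $c_l,c_l'\ge0$ are definable functions of $(\tau,x_{<n})$, the latter being $0$ or the cut points.

Apply the induction hypothesis to these functions, the indicator functions of the pieces, the gaps $\phi_{n,i}$, and the restrictions of $f$ to the graphs. Extend the resulting change of coordinates by the identity in $x_n$. ∎

Extend $w$ by zero outside $U$. Let $\delta_0(x)$ be the supremum of the radii of balls $B\subset U$ centred at $x$ with $\sup_Bw\le2\inf_Bw$, and put $\delta_0=0$ outside $U$. This function is definable, Lipschitz, and positive exactly on $U$.

Apply Lemma 9 to $w$ and $\delta_0$, and rescale so that the box has sides at most $1$. Proposition 8 is invariant under these changes. Now $U$ is a union of cells.

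Fix a small $\varepsilon>0$, and a smooth function $\delta$ on $U$ with $\varepsilon\delta_0/2\le\delta\le\varepsilon\delta_0$ and $|\nabla\delta|\le C\varepsilon$. For $x\in U$ put
$$\tilde\theta_{j,i}(x)=\theta_{j,i}(x_{<j})+3i\,\delta(x),\qquad\rho_j=\max\Big(\delta,\ \min_i|x_j-\tilde\theta_{j,i}|\Big),\qquad s_j=-\log\rho_j\ge0.$$
Then $\rho_j$ is Lipschitz and $\rho_j\sim\ell_j+\delta_0$.

Write $y\approx x$ if $x,y\in U$ and each of $\delta_0,w,\rho_1,\dots,\rho_n$ has comparable values at $x$ and $y$. For $x\in U$ this holds in two situations:

- **(i)** $|y-x|\le c_0\delta_0(x)$, where $c_0>0$ is a constant independent of $\varepsilon$;
- **(ii)** $x$ and $y$ lie in the same cell and all $a_j^\pm(y)\sim a_j^\pm(x)$.

### 5.2. A parametrization

For $\theta=(\theta_0\le\dots\le\theta_q)$ and $r>0$, put $h_i=\min(r,(\theta_{i+1}-\theta_i)/3)$. Let $P(k,r,\theta)$ be the piecewise affine function of $k\in[0,3q]$ with values
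$$\theta_i,\quad\theta_i+h_i,\quad\theta_{i+1}-h_i\qquad\text{at }k=3i,\ 3i+1,\ 3i+2.$$
Call the intervals $[3i+1,3i+2]$ *middle edges*, and the other unit intervals *short edges*. Define $\psi:[0,3q]^n\times\mathbb R^n\to\mathbb R^n$ recursively by
$$\psi_j(k,s)=P\big(k_j,\ e^{-s_j},\ (\theta_{j,i}(\psi_{<j}))_i\big).$$
The map $\psi$ is locally Lipschitz, and
$$|\partial_{s_j}\psi|\lesssim e^{-s_j},\qquad|\partial_{k_j}\psi|\lesssim\begin{cases}e^{-s_j}&\text{on short edges},\\ \phi_{j,i}(\psi_{<j})&\text{on the }i\text{-th middle edge}.\end{cases}\tag{7}$$

Write $\phi=\phi_{j,i}(\psi_{<j})$ and $h=\min(e^{-s_j},\phi/3)$, and let $\kappa\in[0,1]$ be the position of $k_j$ in its edge. On the three edges of $[3i,3i+3]$, the distances from $\psi_j$ to $\theta_{j,i}$ and $\theta_{j,i+1}$ are equivalent, respectively, to
$$(\kappa h,\ \phi),\qquad(h+\kappa\phi,\ h+(1-\kappa)\phi),\qquad(\phi,\ (1-\kappa)h).\tag{8}$$
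Induction on $j$ and Lemma 9 now give:

**(T)** For $k$ in a fixed open face of the unit grid, $\psi(k,s)$ lies in a fixed cell. If this cell is in $U$, then $w\circ\psi$ and $\rho_j\circ\psi$ are equivalent to positive expressions in the $e^{-s_l}$, the nonzero $\kappa_l$ and $1-\kappa_l$, and the $c(\tau)$.

To order the scales, let $\mathcal K=[0,3q]^n\times[1,n]^n$, divided into unit cubes and their faces. Write its points as $z=(k,\lambda)$. For $t\in O_n$, interpolate $i\mapsto T_i(t)$ piecewise affinely on $[1,n]$, and put
$$T_\lambda(t)=(T_{\lambda_1}(t),\dots,T_{\lambda_n}(t)),\qquad\Psi(z,t)=\psi(k,T_\lambda(t)).$$
Let $\mathcal K_U$ be the subcomplex of closed cubes $\sigma$, of any dimension, with $\Psi(\sigma,t)\subset U$. By (T), it does not depend on $t$.

### 5.3. An approximate inverse

For $x\in U$ define $k(x)$, $t(x)$ and $\lambda(x)$ as follows.

- $k_j(x)$ is the unique solution of $P(k_j,\rho_j(x),(\tilde\theta_{j,i}(x))_i)=x_j$.
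- $t(x)\in O_n$ is the point for which $T_1\le\dots\le T_n$ are the numbers $s_j(x)$ in increasing order.
- $\lambda_j(x)=1+\sum_{l\ne j}\zeta(s_j(x)-s_l(x))$, where $\zeta(u)=\min(1,\max(0,(u+1)/2))$.

Let $\sigma(x)$ be the smallest closed cube containing $z(x)=(k(x),\lambda(x))$, and put $x^*=\psi(k(x),s(x))$.

**Lemma 10.** If $\varepsilon$ is small enough, the following hold.

(a) The functions $k_j,\lambda_j,s_j$ are locally Lipschitz with gradients $\lesssim1/\rho_j$. Also $|\nabla t_i|\lesssim e^{T_i}$.

(b) We have $|x^*-x|\le c_0\delta_0(x)$, and $|T_{\lambda_j}(t(x))-s_j(x)|\le1$ for $(k,\lambda)\in\sigma(x)$.

(c) If $(k,\lambda)\in\sigma(x)$ and $|s-s(x)|\lesssim1$, then $\psi(k,s)\approx x$. On this set of $(k,s)$, $\psi$ has Lipschitz constant $\lesssim\rho_j(x)$ in each of $k_j$ and $s_j$. In particular, $\sigma(x)\in\mathcal K_U$.

*Proof.* Suppose $x_j\in[\tilde\theta_{j,i},\tilde\theta_{j,i+1}]$. This interval has length $\tilde\phi\ge3\delta$. Put $a=x_j-\tilde\theta_{j,i}$. On the three thirds of the interval, $k_j(x)-3i$ equals
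$$\min(1,a/\delta),\qquad3a/\tilde\phi,\qquad3-\min(1,(\tilde\phi-a)/\delta).$$
If $k_j(x)$ is interior to a short edge, then $\rho_j=\delta$. If it is interior to a middle edge, then $2\rho_j\le\tilde\phi\le3\rho_j$. This proves the bound for $k_j$. The other bounds in (a) follow from $|\nabla s_j|\lesssim e^{s_j}$, since $\nabla\lambda_j$ involves only those $s_l$ within $1$ of $s_j$.

The function $P$ is uniformly Lipschitz in $\theta$. Induction on $j$ gives $|x^*-x|\le C\delta(x)$, with $C$ independent of $\varepsilon$. Also
$$1+\#\{l:s_l\le s_j-1\}\le\lambda_j(x)\le\#\{l:s_l<s_j+1\},$$
and $|T_i-s_j|<1$ for all integers $i$ in this range. This proves (b).

For (c), let $k'_j=k_j$ if $k_j(x)$ is interior to a short edge, and $k'_j=k_j(x)$ otherwise. Put $y'=\psi(k',s(x))$. By (7), $|y'-x|\le C\delta(x)$, again with $C$ independent of $\varepsilon$. So $y'\approx x$ by (i).

We show by induction on $j$ that $y=\psi(k,s)$ and $y'$ have the same signs and comparable $a_j^\pm$. By the induction hypothesis and Lemma 9, their gaps at level $j$ are comparable. If $k_j=k'_j$, the claim follows from (8). Otherwise $k_j(x)$ is interior to a middle edge. Then the relevant gap $\phi$ at $y'$, hence also at $y$, is $\lesssim\rho_j(x)$. So $h\sim\phi$, and both distances in (8) are $\sim\phi$ along the whole edge.

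Thus $y\approx y'$ by (ii). The Lipschitz bounds follow from (7) and the bound on the gap just obtained. ∎

## 6. Proof of Proposition 8

Put $g=(w\rho_1\cdots\rho_n)^{1/p}$. Call $F\ge0$ on $O_n$ a *majorant* if $F(t)\le e^{|t-\tilde t|}F(\tilde t)$ for all $t,\tilde t$. For a majorant,
$$\big\|F(t(x))/g(x)\big\|_{L^p(U,w)}\lesssim\|F\|_{L^p(O_n)}.\tag{9}$$
Indeed, if $t(x)$ lies in a given unit cube, the $\rho_j(x)$ are determined up to a permutation and bounded factors. By Fubini's theorem, the set where $\ell_j\lesssim r_j$ for all $j$ has volume $\lesssim\prod r_j$. So $\int dx/\prod\rho_j\lesssim1$ over the preimage of each unit cube, and (9) follows by summation.

Let $\omega\in L^p(U,w)$ be closed, and put
$$F(t)=\big\|e^{-|t(\cdot)-t|}\omega\big\|_{L^p(U,w)}.$$
This is a majorant, and $\|F\|_p\lesssim\|\omega\|_p$. All forms constructed below depend linearly on $\omega$.

### Step 1: regularization

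We use de Rham's averaging method. For $e\in[-\frac12,\frac12]^n$, define $y=G_e(x)$ on the box recursively. If $x_j=\theta_{j,i}(x_{<j})+\kappa\,\phi_{j,i}(x_{<j})$ with $\kappa\in[0,1]$, put
$$y_j=\theta_{j,i}(y_{<j})+\big(\kappa+e_j\kappa(1-\kappa)\big)\phi_{j,i}(y_{<j}).$$
By induction and Lemma 9, $G_e$ preserves cells and changes the $a_j^\pm$ and the gaps by bounded factors. So it is well defined and continuous.

Since $|\nabla\kappa|\lesssim1/\phi_{j,i}(x_{<j})$, its derivatives in $(x,e)$ are bounded almost everywhere. Being continuous and definable, it is uniformly Lipschitz. (This is the "standard lift" argument used in [Sh].) The same argument applies to its inverse.

For $v\in[-\frac12,\frac12]^n$ put $\Gamma_{e,v}(x)=G_e(x)+\delta(x)v$. If $\varepsilon$ is small, these are uniformly bi-Lipschitz maps of $U$ into $U$, and $\Gamma_{e,v}(x)\approx x$. Scaling $(e,v)$ to $0$ gives an isotopy to the identity with bounded speed. By the homotopy formula, $\Gamma_{e,v}^*\omega-\omega$ has a primitive of norm $\lesssim\|\omega\|_p$.

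Let $\omega_1$ be the average of $\Gamma_{e,v}^*\omega$ over $(e,v)$. Given $e_{<j}$, the coordinate $y_j$ is uniformly distributed on an interval of length $\sim\ell_j(x)$. So $G_e(x)$ lies in a given cube of side $\delta(x)$ with probability $\lesssim\prod_j\delta(x)/\rho_j(x)$. Hence the law of $\Gamma_{e,v}(x)$ has density $\lesssim1/\prod\rho_j(x)$. Jensen's inequality gives $g|\omega_1|\lesssim F(t(x))$.

Now average $\Gamma_{0,v}^*\omega_1$ against a smooth compactly supported density in $v$. We obtain a smooth closed form $\omega_2$ with
$$\omega-\omega_2=d\xi_0,\qquad\|\xi_0\|_p\lesssim\|\omega\|_p,\qquad g(x)|\omega_2(x)|\lesssim F(t(x)).\tag{10}$$

### Step 2: passage to the model

Let $(V,\partial)$ be the cellular cochain complex of $\mathcal K_U$. Define a $V$-valued form on $O_n$ by fibre integration:
$$(A\omega_2)_\sigma=\int_\sigma\Psi^*\omega_2,$$
with the differentials along $\sigma$ written last. Stokes' formula gives $DA\omega_2=0$.

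For each $\sigma\in\mathcal K_U$ choose a vertex $z_\sigma$, and put $x_\sigma=\Psi(z_\sigma,t)$. Let $\rho_\sigma$ be the product with one factor $\rho_j$ for each direction $k_j$ or $\lambda_j$ of $\sigma$. Define
$$E_\sigma(t)=|t(x_\sigma)-t|+\sup_{z=(k,\lambda)\in\sigma}\Big(\Big|\log\frac{w(\Psi(z,t))}{w(x_\sigma)}\Big|+|s(\Psi(z,t))-s(x_\sigma)|+|T_\lambda(t)-s(x_\sigma)|\Big).$$
This is finite because $\sigma$ is compact. On $\sigma$, for its directions $k_j$ and $\lambda_j$, we have
$$|\partial_{k_j}\Psi|,\ |\partial_{\lambda_j}\Psi|\lesssim e^{CE_\sigma}\rho_j(x_\sigma),\qquad|\partial_{t_i}\Psi|\lesssim e^{CE_\sigma}e^{-T_i}.\tag{11}$$
These bounds follow from (7) and three observations.

- On a middle edge, the gap equals $2\ell_j\lesssim\rho_j$, evaluated at the image of the midpoint.
- If $\lambda_j$ ranges over $[i-1,i]$ on $\sigma$, then $t_i\le2E_\sigma$.
- $T_{\lambda_j}$ depends on $t_i$ only if $\lambda_j>i-1$, and then $T_{\lambda_j}\ge T_i-2E_\sigma$.

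Since $t(x)$ is a Lipschitz function of $s(x)$, (10) also gives $|\omega_2\circ\Psi|\lesssim e^{CE_\sigma}F(t)/g(x_\sigma)$. For a large constant $C_1$, set
$$W_\sigma(t)=e^{-C_1E_\sigma(t)}\frac{g(x_\sigma)}{\rho_\sigma(x_\sigma)},\qquad|v|_t=\max_\sigma W_\sigma(t)|v_\sigma|.$$
Then (11) yields $|A\omega_2|_t\lesssim F(t)$.

These norms are admissible. To see this, replace $w\circ\Psi$ and $\rho_j\circ\Psi$, on each open face, by the positive expressions of (T). This changes $\log W_\sigma$ by $O(1)$. The result is exp-definable in $(t,p,c)$, where the numbers $c=c(\tau)$ are treated as free parameters, restricted to the set where the suprema are finite. It is uniformly Lipschitz in $t$, because suprema preserve a common Lipschitz bound.

Apply Proposition 7. For $\omega$ in a subspace of bounded codimension, $A\omega_2=D\eta$ with $\|\eta\|_p\lesssim\|\omega\|_p$. Consequently
$$JA\omega_2=DJ\eta,\qquad|J\eta|_t\lesssim F_1(t):=\big\|e^{-|\cdot-t|}\eta\big\|_p.\tag{12}$$
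Here $J\eta$ is smooth, and $F_1$ is a majorant with $\|F_1\|_p\lesssim\|\omega\|_p$.

### Step 3: return to $U$

Let $\varpi_\sigma$ be the cubical Whitney form of $\sigma$, pulled back by $z(x)$. It is a product with one factor for each coordinate $z_\nu$ of $\mathcal K$. The factor is $\max(0,1-|z_\nu(x)-i|)$ if the $\nu$-th side of $\sigma$ is $\{i\}$. It is $d\min(1,\max(0,z_\nu(x)-i))$ if that side is $[i,i+1]$.

The map $v\mapsto\sum v_\sigma\varpi_\sigma$ takes $\partial$ to $d$, and the vertex functions sum to $1$. Almost everywhere, $\varpi_\sigma(x)=0$ unless $\sigma\subset\sigma(x)$, so only cubes of $\mathcal K_U$ occur. By Lemma 10(a), $|\varpi_\sigma|\lesssim1/\rho_\sigma$.

For a smooth $V$-valued form $\beta$ on $O_n$, put
$$B\beta=\sum_\sigma t^*\beta_\sigma\wedge\varpi_\sigma.$$
Then $dB=BD$.

If $\sigma\subset\sigma(x)$, Lemma 10 gives $\Psi(z,t(x))\approx x$ for $z\in\sigma$, and $E_\sigma(t(x))\lesssim1$. So $W_\sigma(t(x))\sim g(x)/\rho_\sigma(x)$. Together with $|\nabla t_i|\lesssim e^{T_i}$, this yields
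$$g(x)|B\beta(x)|\lesssim|\beta|_{t(x)}.\tag{13}$$
By (9), (12) and (13), the form $BJ\eta$ is a primitive of $BJA\omega_2$ of norm $\lesssim\|\omega\|_p$.

### Step 4: comparison of $BJA\omega_2$ with $\omega_2$

Fix $b\in(0,1)^n$. Define a locally Lipschitz map $\Theta(x,z,u)$ on $U\times\mathcal K\times[-1,1]$ as follows. For $u\in[-1,0]$ it runs along the segment from $x$ to $x^*$. For $u\in[0,1]$ and $z=(k,\lambda)$,
$$\Theta=\psi\big((1-u)k(x)+uk,\ (1-u)s(x)+uT_\lambda(t(x)+b)\big).$$
For $z\in\sigma(x)$, Lemma 10 gives $\Theta\approx x$. It also gives, almost everywhere and for the directions of $\sigma(x)$,
$$|\partial_x\Theta|+|\partial_u\Theta|\lesssim1,\qquad|\partial_{k_j}\Theta|,\ |\partial_{\lambda_j}\Theta|\lesssim\rho_j(x).\tag{14}$$
For the $x$-derivative, work at a density point of a set on which $\sigma(x)$ is constant. There the Lipschitz constants $\rho_j$ in Lemma 10(c) cancel the gradient bounds $1/\rho_j$.

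By continuity, $\delta_0(\Theta)\gtrsim\delta_0(x)$ for $z\in\sigma$ and $x$ in the closure in $U$ of $\{x:\sigma\subset\sigma(x)\}$. So fibre integrals of $\Theta^*\omega_2$ over $\sigma\times[-1,1]$ are defined near the support of $\varpi_\sigma$. With the usual orientation signs, put
$$\xi_b=\sum_\sigma\pm\Big(\int_{\sigma\times[-1,1]}\Theta^*\omega_2\Big)\wedge\varpi_\sigma.$$
In Stokes' formula for $d\xi_b$, the terms coming from $\partial\sigma$ cancel those containing $d\varpi_\sigma$. What remains is
$$d\xi_b=\sum_\sigma\Big(\int_\sigma\Theta|_{u=1}^*\omega_2\Big)\wedge\varpi_\sigma-\omega_2.$$
Here we used that $\Theta|_{u=-1}=x$, so only vertices contribute at that end. By (10) and (14), $g|\xi_b|\lesssim F(t(x))$.

Average against $\chi(b)\,db$. Since $\Theta|_{u=1}=\Psi(z,t(x)+b)$, the sum becomes $BJA\omega_2$; the chain rule holds for almost every $(x,z,b)$ by Fubini's theorem. By (9), $BJA\omega_2-\omega_2$ therefore has a primitive $\xi_1$ of norm $\lesssim\|\omega\|_p$.

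Altogether, on a subspace of bounded codimension,
$$\omega=d(\xi_0-\xi_1+BJ\eta),$$
and the primitive is linear in $\omega$ with norm $\lesssim\|\omega\|_p$. This proves Proposition 8. ∎

## 7. Proofs of the main results

**Proposition 11.** For a family as in Theorem 1, the spaces $Z^k_p(M_\tau)$ are uniformly solvable.

*Proof.* Let $\Pi_x$ be the orthogonal projection onto the normal space of $M$ at $x$. Let $e(x)$ be the supremum of those $r\le1$ for which both of the following hold:

- $\|D_y\Pi\|\le1/r$ for $y\in M\cap B(x,r)$;
- the map $(y,v)\mapsto y+v$ is injective for such $y$ and normal vectors $|v|<r$.

The function $e$ is definable, positive and $1$-Lipschitz.

For a small constant $c=c(n)$, put $U=\{x+v: x\in M,\ v\perp T_xM,\ |v|<ce(x)\}$. The map $(x,v)\mapsto x+v$ is injective here: if $x+v=x'+v'$ and $e(x')\le e(x)$, then $|x-x'|<2ce(x)$. Its Jacobian is $\sim1$, and the projection $\operatorname{pr}:U\to M$ has bounded derivative.

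Put $w=(e\circ\operatorname{pr})^{m-n}$. Then $\operatorname{pr}^*:L^p(M)\to L^p(U,w)$ is uniformly bounded and commutes with $d$.

The sections $x\mapsto x+\frac c2e(x)\Pi_xa$, for $a$ in the unit ball of $\mathbb R^n$, have uniformly bounded derivatives. Let $S$ be the average of the pull-backs by these sections. Then $|S\xi(x)|$ is at most a constant times the mean of $|\xi|$ on $\operatorname{pr}^{-1}(x)$. So $S$ is uniformly bounded in $L^p$, and it commutes with $d$ by local approximation. Moreover $S\operatorname{pr}^*=I$.

Thus $\operatorname{pr}^*\omega=d\xi$ implies $\omega=dS\xi$, and Proposition 8 applies. ∎

**Proof of Theorem 1.** We use Weil's double complex, as in [Sh], but at scale $r$.

Cover $\mathbb R^n$ by the cubes $Q_i=r(i+(-1,1)^n)$, $i\in\mathbb Z^n$. Take a subordinate partition of unity with $|\nabla\chi_i|\lesssim1/r$. For $I=(i_0,\dots,i_l)$ with $l\le k$, put $M_I=M\cap Q_{i_0}\cap\dots\cap Q_{i_l}$. By (E), the number of nonempty $M_I$ is $\lesssim\nu:=\operatorname{vol}(M)r^{-m}+r^{1-m}$.

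After translation and dilation by $1/r$, all the $M_I$ belong to one uniformly bounded definable family. By Proposition 11 and scaling, on each $M_I$ the operator $d$ has a right inverse $K_I$ of norm $\lesssim r$ on a subspace of the closed forms of bounded codimension. In degree $0$ this subspace is $\{0\}$.

Let $\check\delta$ be the Čech differential, and give cochains the $\ell^p$ sum of their $L^p$ norms. Starting from $\omega^0_i=\omega|_{M_i}$, define
$$\xi^l_I=K_I\omega^l_I,\qquad\omega^{l+1}=\check\delta\xi^l.$$
At each stage $l\le k$, require that every $\omega_I^l$ lie in the domain of $K_I$. Altogether this imposes $\lesssim\nu$ linear conditions on $\omega$. Each $\omega^l$ is closed, since $d\omega^{l+1}=\check\delta\omega^l=0$. We have
$$\|\omega^l\|\lesssim r^l\|\omega\|,\qquad\|\xi^l\|\lesssim r^{l+1}\|\omega\|,\qquad\omega^k=0.$$
For $k=0$ this finishes the proof.

For $k\ge1$, put $(\kappa\zeta)_I=\sum_i\chi_i\zeta_{iI}$, so that $\check\delta\kappa\zeta=\zeta$ for Čech cocycles $\zeta$. Define
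$$\zeta^{k-1}=\xi^{k-1},\qquad\zeta^{l-1}=\xi^{l-1}-d\kappa\zeta^l.$$
Descending induction gives $\check\delta\zeta^l=0$, $d\zeta^l=\omega^l$ and $\|\zeta^l\|\lesssim r^{l+1}\|\omega\|$. The last bound uses $\|d\kappa\zeta^l\|\lesssim r^{-1}\|\zeta^l\|+\|\omega^l\|$.

So $\zeta^0$ is a global primitive of $\omega$, linear in $\omega$, of norm at most $Cr\|\omega\|$. Replace $r$ by $r/C$ and extend the operator to the closure of its domain. ∎

**Proof of Corollary 2.** Part 1 is the case $r=1$ of Theorem 1.

The exact forms are the range of a bounded operator from a Banach space, and they have finite codimension in $Z^k_p$. So they form a closed subspace, and the open mapping theorem gives part 2.

The inverse of $d$, with values in $L^p/\ker d$, is therefore bounded. For every $r$ it has norm at most $r$ on a closed subspace of finite codimension. Such an operator is compact, which gives part 3. ∎

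**Proof of Theorem 3.** Let $\mathfrak q(u)=\|du\|^2+\|d^*u\|^2$. For $u$ in the domain of $\mathfrak q$, write $u=u_1+u_2$ with $u_1\in Z_2^k$ and $u_2\perp Z_2^k$. Suppose that $u_1$ and $du$ lie in the subspaces $Z_r$ of their respective degrees. Then
$$\|u_1\|^2=\langle d^*u,K_ru_1\rangle\le r\|d^*u\|\,\|u_1\|,\qquad\|u_2\|\le\|K_rdu\|\le r\|du\|.$$
So $\|u\|^2\le r^2\mathfrak q(u)$ on a subspace of codimension $\lesssim\operatorname{vol}(M)r^{-m}+r^{1-m}$. Taking $r=(2\lambda)^{-1/2}$ proves (1), and hence compactness of the resolvent.

For compact $M$, Weyl's law is classical. Otherwise let $M_\eta=\{x\in M:\operatorname{dist}(x,\overline M\setminus M)<\eta\}$. These sets form a definable family, $M\setminus M_\eta$ is compact, and $\operatorname{vol}(M_\eta)\to0$ as $\eta\to0$.

Choose a compact smooth domain $\Omega\subset M$ containing $M\setminus M_\eta$ in its interior. Choose smooth functions with $\chi_1^2+\chi_2^2=1$, such that $\chi_1$ is supported in the interior of $\Omega$ and $\chi_2$ vanishes near $M\setminus M_\eta$.

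For $u$ in the domain of $\mathfrak q$, ellipticity gives $\chi_1u\in H_0^1(\Omega)$. Also $\chi_2u$ lies in the form domain on $M_\eta$, because multiplication by $\chi_2$ maps the domain of $d$ on $M_\eta$ into its domain on $M$. The IMS localization formula gives
$$\mathfrak q(\chi_1u)+\mathfrak q(\chi_2u)\le\mathfrak q(u)+C_\eta\|u\|^2.$$
Let $\mathcal N^0_\Omega$ be the counting function of $\mathfrak q$ on $H^1_0(\Omega)$. By the min–max principle,
$$\mathcal N^0_\Omega(\lambda)\le\mathcal N_M(\lambda)\le\mathcal N^0_\Omega(\lambda+C_\eta)+\mathcal N_{M_\eta}(\lambda+C_\eta).$$
The classical Weyl law holds for $\mathcal N^0_\Omega$. By (1),
$$\limsup_{\lambda\to\infty}\lambda^{-m/2}\mathcal N_{M_\eta}(\lambda)\le C\operatorname{vol}(M_\eta),$$
with $C$ independent of $\eta$. Let $\lambda\to\infty$ and then $\eta\to0$. ∎
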